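\documentclass[12pt]{amsart}
\usepackage{amssymb}

\title{Complete cohomology and torsion in arbitrary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Corollary}[Lemma]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Fin}{{\tt Fin}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\cd}{\mathrm{cd}}
\newcommand{\pd}{\mathrm{pd}}
\newcommand{\hH}{\widehat{H}}
\newcommand{\hExt}{\widehat{\mathrm{Ext}}{}}

\begin{document}

\begin{abstract}
We prove that a group $G$ has no elements of prime order $p$ if and
only if the complete Ext-groups between permutation $\F_pG$-modules
vanish in all negative degrees. In that case, the complete cohomology
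ring $\hH^0(G,\F_p)$ satisfies the identity $x^p=x$. If $G$ is
torsion-free, then $\hH^0(G,\Z)$ is a binomial ring. We also prove
that the complete cohomology of a group is torsion if and only if the
group has a finite dimensional classifying space for proper actions
and a bound on the orders of its finite subgroups. These results
require no hierarchical or finiteness hypothesis. They are applied to
actions on finite dimensional complexes, whose homology need not be
finitely generated, and to resolutions with recurring syzygies.
\end{abstract}

\maketitle
\tableofcontents

\addtocounter{section}{-1}
\section{Introduction}

\noindent
The mod $p$ cohomology of a space vanishes in negative degrees. In
degree zero it is a ring of $\F_p$-valued functions, so that $x^p=x$
for all of its elements. Both properties are lost when the suspension
functor is inverted: a spectrum may have cohomology in every degree,
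and it has no diagonal map in general.

In the cohomology theory of a group $G$, one may similarly invert the
syzygy functor. The outcome is the complete cohomology $\hH^*(G,\_\!\_)$
of Vogel \cite{Go}, Benson and Carlson \cite{BC} and Mislin \cite{M}.
It agrees with Tate cohomology for finite groups and with Farrell
cohomology \cite{F} for groups of finite virtual cohomological
dimension. In these classical cases, it is computed by a doubly
infinite acyclic complex of projective modules, it consists of torsion
groups and it is typically non-zero in infinitely many negative degrees.
For an arbitrary group, Kropholler \cite{K} showed that $\hH^0(G,\Z)=0$
if and only if $\cd_{\Z}G<\infty$.

A basic problem is to decide how much of this theory is due to the
finite subgroups of $G$. The usual method is induction along a
hierarchy of actions on finite dimensional contractible complexes
\cite{K,KM}. In this way, Emmanouil and Talelli \cite{ET} have recently
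proved that all acyclic complexes of projective $\Z G$-modules are
contractible, when $G$ is a torsion-free group in a large hierarchical
class $\overline{\mathfrak{F}}$. The method gives no information about
groups outside the hierarchy. In this paper, we obtain two results that
hold for all groups. The first one says that, in the absence of
torsion, the two properties of spaces mentioned above survive the
inversion of the syzygy functor.

\medskip

\noindent
{\bf Theorem A.}
{\em The following conditions are equivalent for a group $G$ and a
prime $p$:

(i) $G$ has no elements of order $p$.

(ii) $\hExt^i_{\F_pG}(U,V)=0$ for all permutation $\F_pG$-modules
$U,V$ and all $i<0$.

\noindent
If these conditions hold, then $x^p=x$ for all $x\in\hH^0(G,\F_p)$.}

\medskip

\noindent
In particular, $\hH^i(G,\F_p)=0$ for any torsion-free group $G$ and any
$i<0$. A version for groups with torsion is given in Theorem 2.3. The
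second result determines the groups that share with the classical
examples the property of having torsion complete cohomology.

\medskip

\noindent
{\bf Theorem B.}
{\em The following conditions are equivalent for a group $G$:

(i) $\hH^0(G,\Z)$ is a torsion group.

(ii) For some $n\geq 0$, the group $H^{n+1}(G,M)$ is torsion for all
$\Z G$-modules $M$.

(iii) The finite subgroups of $G$ have bounded order and the
classifying space for proper actions $\underline{E}G$ has a finite
dimensional model.}

\medskip

\noindent
The implication (iii)$\rightarrow$(ii) is classical. Kropholler
\cite{K} used torsion in complete cohomology to bound the orders of
finite subgroups; see also \cite{LN}. The point of Theorem B is that
torsion also forces finite dimensionality. Kropholler and Mislin
\cite{KM} and L\"uck \cite{L} construct finite dimensional models for
$\underline{E}G$ from bounds on certain projective dimensions. We prove
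that (ii) implies such bounds and then apply L\"uck's theorem. For
torsion-free groups, we obtain a form of Serre's theorem \cite{S} in
which no subgroup of finite index appears: if $m\geq 1$ annihilates the
functor $H^{n+1}(G,\_\!\_)$, then $\cd_{\Z}G\leq mn$.

Both proofs replace a chain map by a map of simplicial sets and apply a
non-linear operation to its values. The operation is the $p$-th power
for Theorem A and a $\lambda$-operation for Theorem B. It takes values
in the chains on a symmetric product, which is again finite dimensional
and has finite stabilizers where this matters. The ingredients are well
known in other settings. Products of complexes are used in Serre's
proof, and the simplicial treatment of symmetric products is due to
Dold \cite{D}. The argument in Section 2 is modelled on the identity
$P^0=1$ for Steenrod operations and on the vanishing of the Frobenius
map on the higher homotopy groups of a simplicial commutative
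$\F_p$-algebra; cf.\ \cite[\S 11]{BS}.

Applications are given in Section 4. We do not obtain an analogue of
Theorem A in characteristic zero. For a torsion-free group $G$, we show
that the groups $\hH^i(G,\Z)$, $i<0$, are rational vector spaces, but
we do not know whether they vanish. For this reason, the conjecture of
Mislin and Talelli \cite{MT} on torsion-free groups with periodic
syzygies is not settled here; see Corollary 4.5 and Remark 4.6.

\medskip

\noindent
{\em Notations and terminology.}
The letter $k$ denotes either $\Z$ or $\F_p$. Modules are left modules
and are not assumed to be finitely generated. Unadorned tensor products
are over $k$, with the diagonal action of the group. A permutation
module is a module $k[I]$, where $I$ is any $G$-set. Complexes are
graded homologically and $M[j]$ is the module $M$ placed in degree $j$.

\section{Preliminaries}

\noindent
This Section collects the facts that we need about complete cohomology,
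simplicial sets and proper actions.

\medskip

\noindent
{\sc I.\ Complete cohomology.}
Let $\cD=\cD(kG)$ be the derived category of complexes of $kG$-modules
with bounded homology. The objects that are isomorphic to bounded
complexes of projective modules form a thick subcategory
$\Fin=\Fin(kG)$. We denote by $\cS=\cS(kG)$ the Verdier quotient
$\cD/\Fin$. The complete Ext-groups of two modules $M,N$ are
\[ \hExt^i_{kG}(M,N)=\varinjlim_s\mathrm{Ext}^{i+s}_{kG}(M,\Omega^sN)
   \simeq\Hom_{\cS}(M,N[i]) ; \]
see \cite{M} for the first description and \cite{Be,Bu} for the second
one, which is used in all proofs below. We let
$\hH^i(G,N)=\hExt^i_{kG}(k,N)$. A morphism of $\cD$ vanishes in $\cS$
precisely when it factors through an object of $\Fin$. In particular, a
module vanishes in $\cS$ precisely when it has finite projective
dimension.

Any object of $\cD$ is isomorphic to a bounded complex of $k$-free
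modules, and the tensor product of a projective module with a $k$-free
module is projective. Hence, the derived tensor product makes $\cS$ a
symmetric monoidal category with unit $k$. As in any such category,
composition and tensor product agree on the endomorphism ring
$\hH^0(G,k)$ of the unit, and this ring is commutative.

\begin{Lemma}
Let $G$ be a group and $p$ a prime.

(i) For any subgroup $H\subseteq G$ we have
$\hExt^i_{kG}(k[G/H],k)\simeq\hH^i(H,k)$.

(ii) There is a long exact sequence
\[ \cdots\longrightarrow\hH^{i-1}(G,\F_p)\longrightarrow\hH^i(G,\Z)
   \stackrel{p}{\longrightarrow}\hH^i(G,\Z)
   \stackrel{\rho}{\longrightarrow}\hH^i(G,\F_p)\longrightarrow\cdots , \]
where $\hH^*(G,\F_p)$ is computed over $\F_pG$ and $\rho$ is a ring
homomorphism in degree zero.
\end{Lemma}

\noindent
{\em Proof.}
Induction and restriction preserve the subcategories $\Fin$, so that
the adjunction between them passes to the Verdier quotients. This
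proves (i). The same applies to the functor
$\F_p\otimes^{\bf L}_{\Z}\_\!\_$ and restriction along
$\Z G\rightarrow\F_pG$, since $\pd_{\Z G}\F_pG=1$. We obtain (ii) by
applying $\Hom_{\cS(\Z G)}(\Z,\_\!\_)$ to the triangle
$\Z\stackrel{p}{\rightarrow}\Z\rightarrow\F_p\rightarrow\Z[1]$; the map
$\rho$ is induced by the functor $\F_p\otimes^{\bf L}_{\Z}\_\!\_$.
\hfill $\Box$

\medskip

\noindent
{\sc II.\ Simplicial sets and symmetric products.}
For a simplicial $G$-set $Y$, we denote by $k[Y]$ the simplicial
$kG$-module spanned by $Y$, by $C(Y)$ its normalized chain complex and
by $\varepsilon$ the augmentation to $k$. The module $C_i(Y)$ is the
permutation module on the non-degenerate $i$-simplices. We write
$\dim Y\leq n$ if there are no such simplices for $i>n$. The simplicial
$G$-set $EG$, with $(EG)_i=G^{i+1}$, is free and contractible; its
$n$-skeleton is denoted by $EG^{(n)}$.

By the Dold--Kan theorem \cite[Theorem 8.4.1]{W}, normalization is an
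equivalence between simplicial $kG$-modules and non-negatively graded
complexes of $kG$-modules. Consequently, if $X$ is a simplicial $G$-set
and $A$ is a simplicial $kG$-module, then the $kG$-linear chain maps
from $C(X)$ to the normalization of $A$ correspond bijectively to the
maps of simplicial $G$-{\em sets} $X\rightarrow A$. We use the same
letter for both.

The $m$-th symmetric product $SP^mY$ is the quotient of $Y^m$ by the
symmetric group.

\begin{Lemma}
Let $Y$ be a simplicial $G$-set with $\dim Y\leq n$ and let $m\geq 1$.

(i) Both $Y^m$ and $SP^mY$ have dimension at most $mn$.

(ii) If a simplex of $SP^mY$ has a coordinate with trivial stabilizer,
then its own stabilizer has order at most $m$.
\end{Lemma}

\noindent
{\em Proof.}
Dimension is subadditive under products and does not increase under
surjections, whence (i). The stabilizer in (ii) acts freely on the set
of those coordinates that have trivial stabilizer. This set is
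non-empty and has at most $m$ elements. \hfill $\Box$

\medskip

\noindent
We shall use Lemma 1.2 together with the isomorphism
$k[G/H]\otimes M\simeq\mathrm{ind}_H^G\mathrm{res}_H^GM$. It shows that
$C(Y)\otimes M$ is a complex of projective modules, whenever $M$ is
projective over the stabilizers of all simplices of $Y$.

\medskip

\noindent
{\sc III.\ Proper actions.}
A model for $\underline{E}G$ is a $G$-CW-complex with finite
stabilizers, in which every finite subgroup has a contractible fixed
set. We say that a group $W$ has property $b(d)$ if $\pd_{\Z W}M\leq d$
for any $\Z W$-module $M$ that is projective over all finite subgroups
of $W$. The following result is due to L\"uck and builds on \cite{KM}.

\begin{Theorem}
(\cite{L}) Let $G$ be a group with a bound on the lengths of its chains
of finite subgroups. Assume that there is an integer $d$, such that
$N_G(H)/H$ has property $b(d)$ for any finite subgroup $H\subseteq G$.
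Then, $\underline{E}G$ has a finite dimensional model. \hfill $\Box$
\end{Theorem}

\section{Complete cohomology in non-positive degrees}

\noindent
Throughout this Section, $G$ is any group and $k=\F_p$. We fix a
commutative $k$-algebra $R$, not necessarily unital, on which $G$ acts
by automorphisms and in which $r^p=r$ for all $r$. Any permutation
module $k[J]$ is such an algebra, being the algebra of finitely
supported functions $J\rightarrow k$. Let
$\mu:R^{\otimes p}\rightarrow R$ be the multiplication.

Let $X$ be a free simplicial $G$-set with bounded homology and
$\Delta:C(X)\rightarrow C(X)^{\otimes p}$ its iterated
Alexander--Whitney diagonal. For a morphism $u:C(X)\rightarrow R$ in
$\cS$, we define
\[ u^p=\mu\circ u^{\otimes p}\circ\Delta:C(X)\longrightarrow R . \]
In order to compare $u$ with $u^p$, we first represent $u$ by a map of
simplicial sets.

Let $(L,A)$ be a pair of finite dimensional simplicial $G$-sets and
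write $C(L,A)=C(L)/C(A)$. If $N$ is a module with $C(A)\otimes N\in\Fin$,
then the first arrow in
\[ C(L,A)\otimes N\longleftarrow C(L)\otimes N
   \stackrel{\varepsilon\otimes 1}{\longrightarrow}N \]
is invertible in $\cS$. We thus obtain a morphism
$e^N_{L,A}:C(L,A)\otimes N\rightarrow N$ in $\cS$, which is natural for
maps between such pairs. If $A$ is free, then $e^N_{L,A}$ is defined for
all $N$ and equals $e^k_{L,A}\otimes 1_N$.

\begin{Lemma}
Let $u:C(X)\rightarrow R$ be a morphism in $\cS$. There exist an
integer $n\geq 0$ and a $kG$-linear chain map
$x:C(X)\rightarrow C(K,Y)\otimes R$, where $Y=EG^{(n)}$ and $K$ is the
cone on $Y$, such that $u=e^R_{K,Y}\circ x$.
\end{Lemma}

\noindent
{\em Proof.}
Write $u=s^{-1}f$, where $f:C(X)\rightarrow D$ and $s:R\rightarrow D$
are morphisms of $\cD$ and there is a triangle
\[ P\stackrel{a}{\longrightarrow}R\stackrel{s}{\longrightarrow}D
   \longrightarrow P[1] \]
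with $P$ a bounded complex of projective modules. Choose $n\geq 0$ such
that $P_i=0$ for $i>n$. The morphism $a$ lifts along the
quasi-isomorphism $C(EG)\otimes R\rightarrow R$ to a chain map, whose
image is necessarily contained in $C(Y)\otimes R$.

Since $K$ is contractible, we have a morphism
$\pi:R\simeq C(K)\otimes R\rightarrow C(K,Y)\otimes R$ in $\cD$, whose
inverse in $\cS$ is $e^R_{K,Y}$. As $a$ factors through the
augmentation of $C(Y)\otimes R$, we have $\pi a=0$ and hence $\pi=ts$
for some morphism $t$ of $\cD$. Then, $u=\pi^{-1}tf$ in $\cS$. Finally,
$tf$ is represented by a chain map, because $C(X)$ is a non-negatively
graded complex of free modules. \hfill $\Box$

\begin{Proposition}
Let $M$ be a $kG$-module that is projective over every subgroup of
order $p$. Then, $u^p\otimes 1_M=u\otimes 1_M$ for any morphism
$u:C(X)\rightarrow R$ in $\cS$.
\end{Proposition}

\noindent
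{\em Proof.}
Let $Y$, $K$ and $x$ be as in Lemma 2.1. We consider the simplicial
subset $T\subseteq K^p$ of those tuples that have at least one
coordinate in $Y$, and its image $\overline{T}\subseteq SP^pK$. The
diagonal and the quotient map are maps of pairs
\[ (K,Y)\stackrel{\delta}{\longrightarrow}(SP^pK,\overline{T})
   \stackrel{q}{\longleftarrow}(K^p,T) . \]
The action of $G$ on $T$ is free. By Lemma 1.2, the stabilizer of a
simplex of $\overline{T}$ has order at most $p$; its order is therefore
either equal to $p$ or invertible in $k$. In both cases $M$ is
projective over it, so that $C(\overline{T})\otimes R\otimes M\in\Fin$.
Hence, the morphism $e^{R\otimes M}$ is defined for all three pairs.

We view $x$ as a map of simplicial $G$-sets
$X\rightarrow A\otimes R$, where $A=k[K]/k[Y]$. Since
$A^{\otimes p}=k[K^p]/k[T]$, we may form the map of simplicial
$kG$-modules
\[ z:k[X]\stackrel{\mathrm{diag}}{\longrightarrow}k[X]^{\otimes p}
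   \stackrel{x^{\otimes p}}{\longrightarrow}
   A^{\otimes p}\otimes R^{\otimes p}
   \stackrel{1\otimes\mu}{\longrightarrow}(k[K^p]/k[T])\otimes R . \]
Explicitly, if $\sigma$ is a simplex of $X$ and
$x(\sigma)=\sum_aa\otimes r_a$, then
\[ z(\sigma)=\sum_{a_1,\ldots,a_p}(a_1,\ldots,a_p)\otimes
   r_{a_1}\cdots r_{a_p} . \]
The number of distinct rearrangements of a non-constant $p$-tuple is
divisible by $p$. As $R$ is commutative, only the constant tuples
contribute to $qz(\sigma)$. Since $r_a^p=r_a$, we conclude that
\begin{equation}
 qz=\delta x .
\end{equation}
This is an equality of simplicial maps, and hence of chain maps. The
naturality of $e^{R\otimes M}$ now gives
\begin{equation}
 u\otimes 1_M
 =e^{R\otimes M}_{SP^pK,\overline{T}}\circ(\delta x\otimes 1_M)
 =e^{R\otimes M}_{SP^pK,\overline{T}}\circ(qz\otimes 1_M)
 =(e^R_{K^p,T}\circ z)\otimes 1_M .
\end{equation}

It remains to identify $e^R_{K^p,T}\circ z$. The Alexander--Whitney map
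is natural for maps of simplicial $k$-modules. Therefore, the map
$C(K^p)\rightarrow C(K)^{\otimes p}$, which preserves augmentations,
covers the corresponding map
$\alpha:C(K^p,T)\rightarrow C(K,Y)^{\otimes p}$. It follows that
$e^k_{K^p,T}=(e^k_{K,Y})^{\otimes p}\circ\alpha$ in $\cS$. Naturality
also shows that
$(\alpha\otimes 1_R)\circ z=(1\otimes\mu)\circ x^{\otimes p}\circ\Delta$.
Hence,
\[ e^R_{K^p,T}\circ z
   =\mu\circ(e^R_{K,Y}\circ x)^{\otimes p}\circ\Delta=u^p \]
and the result follows from (2). \hfill $\Box$

\begin{Theorem}
Let $G$ be any group and $M$ an $\F_pG$-module that is projective over
every subgroup of order $p$.

(i) If $U,V$ are permutation $\F_pG$-modules, $j>0$ and
$v\in\hExt^{-j}_{\F_pG}(U,V)$, then $v\otimes 1_M=0$.

(ii) If $u\in\hH^0(G,\F_p)$, then $(u^p-u)\otimes 1_M=0$.
\end{Theorem}

\noindent
{\em Proof.}
(i) We let $R=V$, write $U=k[I]$ and view $v$ as a morphism
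$U[j]\rightarrow R$ in $\cS$. Let $S^j$ be the standard $j$-simplex with
its boundary collapsed to a point, equipped with the trivial action,
and put $X=EG\times I\times S^j$. The composition
\[ \tau:C(X)\longrightarrow C(I\times S^j)=U\oplus U[j]
   \longrightarrow U[j] \]
is a split epimorphism in $\cD$, since the first arrow is a
quasi-isomorphism. By the naturality of $\Delta$, the map
$\tau^{\otimes p}\circ\Delta$ factors through a chain map
$C(I\times S^j)\rightarrow U^{\otimes p}[pj]$. The latter is zero, as
$pj>j$. Hence, $(v\tau)^p=0$ and Proposition 2.2 shows that
$v\tau\otimes 1_M=0$. Since $\tau$ is a split epimorphism, it follows
that $v\otimes 1_M=0$.

(ii) We let $R=k$ and $X=EG$. Under the isomorphism $C(EG)\simeq k$, the
diagonal $\Delta$ becomes the canonical isomorphism
$k\simeq k^{\otimes p}$. Thus, the morphism $u^p$ of Proposition 2.2 is
the $p$-th power of $u$ in the ring $\hH^0(G,k)$. \hfill $\Box$

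\medskip

\noindent
{\em Proof of Theorem A.}
If $G$ has no elements of order $p$, we may let $M=\F_p$ in Theorem 2.3.
This proves (i)$\rightarrow$(ii) and the final assertion. If
$H\subseteq G$ has order $p$, then Lemma 1.1(i) shows that
$\hExt^{-1}_{\F_pG}(\F_p[G/H],\F_p)\simeq\hH^{-1}(H,\F_p)\neq 0$.
\hfill $\Box$

\medskip

\noindent
A commutative ring is called binomial if it is torsion-free as an
abelian group and closed under the operations $x\mapsto\binom{x}{m}$,
$m\geq 1$. Equivalently, it is torsion-free and $x^p-x$ is divisible by
$p$ for any element $x$ and any prime $p$; cf.\ \cite{El}.

\begin{Corollary}
Let $G$ be a torsion-free group. Then, $\hH^0(G,\Z)$ is a binomial ring
and $\hH^i(G,\Z)$ is a $\Q$-vector space for all $i<0$.
\end{Corollary}

\noindent
{\em Proof.}
Let $p$ be a prime. By Theorem A and Lemma 1.1(ii), multiplication by
$p$ is bijective on $\hH^i(G,\Z)$ for $i<0$ and injective for $i=0$.
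Moreover, $\hH^0(G,\Z)/p\hH^0(G,\Z)$ is a subring of $\hH^0(G,\F_p)$,
where the identity $x^p=x$ holds. \hfill $\Box$

\medskip

\noindent
{\bf Remark 2.5.}
The ring in Corollary 2.4 may be much larger than $\Z$. Let $G$ be the
free product of the groups $\Z^n$, $n\geq 1$. For $s\geq 2$ we have
$H^s(G,\Omega^s\Z)=\prod_nH^s(\Z^n,\Omega^s\Z)$. The $n$-th factor
vanishes if $n<s$, whereas the connecting maps identify it with
$H^0(\Z^n,\Z)=\Z$ if $n>s$. Passing to the limit, we obtain an
isomorphism of abelian groups $\hH^0(G,\Z)\simeq\prod_n\Z/\bigoplus_n\Z$.
\addtocounter{Lemma}{1}

\section{Groups whose complete cohomology is torsion}

\noindent
We now let $k=\Z$ and prove Theorem B. If $X,Y$ are simplicial
$G$-sets, we say that a $\Z G$-linear chain map $f:C(X)\rightarrow C(Y)$
has degree $m$ if $\varepsilon f_0=m\varepsilon$. The main step is that
the degree can be made equal to one, at the cost of passing to a
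symmetric product.

\begin{Lemma}
If there is a chain map $C(X)\rightarrow C(Y)$ of degree $m\geq 1$, then
there is a chain map $C(X)\rightarrow C(SP^mY)$ of degree one.
\end{Lemma}

\noindent
{\em Proof.}
For any set $J$, we identify $\Z[SP^mJ]$ with the group of homogeneous
polynomials of degree $m$ in commuting variables $y\in J$. Given
$c=\sum_yn_yy\in\Z[J]$, let $\lambda(c)\in\Z[SP^mJ]$ be the coefficient
of $t^m$ in the formal power series
\[ \prod_{y\in J}(1+yt)^{n_y} . \]
Negative exponents are allowed here, since $1+yt$ is invertible. The
function $\lambda$ is not additive, but it is natural for all maps of
sets $\phi:J\rightarrow J'$. Indeed, the substitution $y\mapsto\phi(y)$
transforms the series attached to $c$ into the series attached to
$\phi(c)$. Letting $J'$ be a point, we obtain
\begin{equation}
 \varepsilon\lambda(c)=\binom{\varepsilon(c)}{m} .
\end{equation}
By naturality, $\lambda$ defines a map of simplicial $G$-sets
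$\Z[Y]\rightarrow\Z[SP^mY]$.

The given chain map corresponds to a map of simplicial $G$-sets
$f:X\rightarrow\Z[Y]$. We have $\varepsilon f(\sigma)=m$ for all
vertices $\sigma$, and hence for all simplices, as the face maps
preserve $\varepsilon$. In view of (3), the chain map that corresponds
to $\lambda f:X\rightarrow\Z[SP^mY]$ has degree $\binom{m}{m}=1$.
\hfill $\Box$

\medskip

\noindent
For $m\geq 1$ and $n\geq 0$, we say that $G$ has property $c(m,n)$ if
there is a chain map $C(EG)\rightarrow C(Y)$ of degree $m$, for some
free simplicial $G$-set $Y$ with $\dim Y\leq n$.

\begin{Proposition}
If $G$ has property $c(m,n)$, then it has property $b(mn)$ and the order
of any finite subgroup of $G$ divides $m$.
\end{Proposition}

\noindent
{\em Proof.}
Let $M$ be a $\Z G$-module that is projective over all finite
subgroups. Then, $M$ is $\Z$-free and $P=C(EG)\otimes M$ is a projective
resolution of $M$. By Lemma 1.2, $P'=C(SP^mY)\otimes M$ is a complex of
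projective modules that vanishes above degree $mn$. Lemma 3.1 provides
a chain map $P\rightarrow P'$ that is compatible with the augmentations
to $M$, and the comparison theorem provides such a map
$P'\rightarrow P$. Their composition is homotopic to the identity of
$P$ and vanishes above degree $mn$. Hence, $\pd_{\Z G}M\leq mn$.

Multiplication by $m$ on $\Z$ factors through $C(Y)$ in $\cD(\Z G)$, and
this remains true after restriction to a finite subgroup $H$. Thus, $m$
annihilates the group
$H^{n+1}(H,\Omega^{n+1}\Z)\simeq\hH^0(H,\Z)=\Z/|H|\Z$. \hfill $\Box$

\begin{Lemma}
If $G$ has property $c(m,n)$ and $H\subseteq G$ is a subgroup of finite
order $h$, then $W=N_G(H)/H$ has property $c(mh^n,n)$.
\end{Lemma}

\noindent
{\em Proof.}
Taking $H$-coinvariants in the given chain map, we obtain a
$\Z W$-linear chain map $f:C(EG/H)\rightarrow C(Y/H)$ of degree $m$. The
simplicial $W$-set $Y/H$ is free and has dimension at most $n$. The
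homology of $C(EG/H)$ is $H_*(H,\Z)$, which is annihilated by $h$ in
positive degrees.

We construct $\Z W$-linear maps $g_i:C_i(EW)\rightarrow C_i(EG/H)$ for
$i\leq n+1$, commuting with the differentials. Since $EG/H$ is
connected, we can choose $g_0,g_1$ with $\varepsilon g_0=\varepsilon$.
Assume that $g_0,\ldots,g_i$ are given, where $1\leq i\leq n$. The map
$g_i\partial_{i+1}$ takes values in the cycles and hence
$hg_i\partial_{i+1}$ takes values in the boundaries. We multiply
$g_0,\ldots,g_i$ by $h$ and then define $g_{i+1}$, using the
projectivity of $C_{i+1}(EW)$. At the end, we have
$\varepsilon g_0=h^n\varepsilon$.

Since $f_ng_n\partial_{n+1}=f_n\partial_{n+1}g_{n+1}=0$, the maps
$f_ig_i$, $i\leq n$, define a chain map $C(EW)\rightarrow C(Y/H)$ of
degree $mh^n$. \hfill $\Box$

\medskip

\noindent
The following result contains Theorem B.

\begin{Theorem}
The following conditions are equivalent for a group $G$:

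(i) $\hH^0(G,\Z)$ is a torsion group.

(ii) For some $n\geq 0$, the group $H^{n+1}(G,M)$ is torsion for all
$\Z G$-modules $M$.

(iii) The finite subgroups of $G$ have bounded order and
$\underline{E}G$ has a finite dimensional model.

(iv) $G$ has property $c(m,n)$ for some $m,n$.
\end{Theorem}

\noindent
{\em Proof.}
(i)$\rightarrow$(ii): For some $m\geq 1$, multiplication by $m$ on $\Z$
factors in $\cD$ through a bounded complex of projective modules. If
that complex vanishes above degree $n\geq 0$, then $m$ annihilates
$H^{n+1}(G,\_\!\_)$.

(ii)$\rightarrow$(iv): Write $C=C(EG)$ and let $Z\subseteq C_n$ be the
image of $\partial_{n+1}$. The class of the cocycle
$\partial_{n+1}:C_{n+1}\rightarrow Z$ in $H^{n+1}(G,Z)$ is annihilated
by some $m\geq 1$. Thus, $m\partial_{n+1}=\theta\partial_{n+1}$ for a
$\Z G$-linear map $\theta:C_n\rightarrow Z$. We let $f_i$ be
multiplication by $m$ for $i<n$, $f_n=m-\theta$ and $f_i=0$ for $i>n$.
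Then, $f$ is a chain map $C\rightarrow C(EG^{(n)})$ of degree $m$.

(iv)$\rightarrow$(i): Multiplication by $m$ on $\Z$ factors through
$C(Y)\in\Fin$. Hence, $m\cdot 1=0$ in the ring $\hH^0(G,\Z)$.

(iv)$\rightarrow$(iii): By Proposition 3.2, any finite subgroup
$H\subseteq G$ has order at most $m$. Lemma 3.3 and Proposition 3.2 then
show that $N_G(H)/H$ has property $b(nm^{n+1})$. This bound does not
depend on $H$, so that Theorem 1.3 applies.

(iii)$\rightarrow$(ii): Consider an $n$-dimensional model for
$\underline{E}G$ and a common multiple $r$ of the orders of the finite
subgroups. There is a spectral sequence
\[ E_1^{a,b}=\prod_{\sigma}H^b(G_{\sigma},M)\Longrightarrow H^{a+b}(G,M) , \]
where $\sigma$ runs through representatives of the orbits of $a$-cells;
cf.\ \cite[Chapter VII]{Br}. In total degree $n+1$ there are at most
$n+1$ non-zero terms, all of which have $b>0$. Hence, $r^{n+1}$
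annihilates $H^{n+1}(G,M)$. \hfill $\Box$

\begin{Corollary}
Let $G$ be a torsion-free group. If $m\geq 1$ annihilates
$H^{n+1}(G,M)$ for all $\Z G$-modules $M$, then $\cd_{\Z}G\leq mn$.
\end{Corollary}

\noindent
{\em Proof.}
The proof of (ii)$\rightarrow$(iv) above shows that $G$ has property
$c(m,n)$. We apply Proposition 3.2 to the trivial module $\Z$.
\hfill $\Box$

\medskip

\noindent
{\bf Remarks 3.6.}
(i) If $G$ has a subgroup of index $m$ and cohomological dimension $n$,
then the transfer shows that $m$ annihilates $H^{n+1}(G,\_\!\_)$. In
this way, Corollary 3.5 recovers the finiteness assertion in Serre's
theorem.

(ii) The bound $mn$ cannot be replaced by $n$. Bestvina and Mess
\cite{BM} construct a torsion-free group $G$ of type FP with
$\cd_{\Z}G=3$ and $H^3(G,\Z G)=\Z/2\Z$. For this group, $2$ annihilates
$H^3(G,M)=H^3(G,\Z G)\otimes_{\Z G}M$ for all $M$.

(iii) The groups of Theorem 3.4 belong to Kropholler's class
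${\scriptstyle{{\bf H}}}_1\mathfrak{F}$. Hence, the results of \cite{ET}
on acyclic complexes of projective, flat and injective modules apply to
any group whose complete cohomology is torsion.
\addtocounter{Lemma}{1}

\section{Applications}

\noindent
We apply the two theorems to actions on finite dimensional complexes
and to projective resolutions. As before, the groups are subject only
to the hypotheses stated.

\medskip

\noindent
{\sc I.\ Actions on finite dimensional complexes.}
Let ${\tt Perm}(\F_pG)$ be the class of modules that admit a finite
filtration whose quotients are direct summands of permutation modules.

\begin{Proposition}
Assume that $G$ has no elements of order $p$. Let $P$ be a bounded
complex of projective $\F_pG$-modules, all of whose homology modules
are in ${\tt Perm}(\F_pG)$. Then, all of these homology modules have
finite projective dimension.
\end{Proposition}

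\noindent
{\em Proof.}
By Theorem A and induction on the lengths of the filtrations, we have
\begin{equation}
 \Hom_{\cS}(U,V[i])=0\quad\mbox{for all $U,V\in{\tt Perm}(\F_pG)$ and
 $i<0$.}
\end{equation}
We prove the assertion for all objects $P\in\Fin$ with homology in
${\tt Perm}(\F_pG)$, by induction on the number of non-zero homology
modules. Let $U=H_t(P)$ be the highest one and consider the truncation
triangle
\[ U[t]\longrightarrow P\longrightarrow P'\longrightarrow U[t+1] . \]
Since $P$ vanishes in $\cS$, the objects $P'$ and $U[t+1]$ are
isomorphic there. On the other hand, $P'$ is an iterated extension of
the objects $H_i(P)[i]$ with $i<t$, so that $\Hom_{\cS}(U[t+1],P')=0$ by
(4). An isomorphism can only be zero if its source and target vanish.
Hence, $U$ and $P'$ belong to $\Fin$ and the induction hypothesis
applies to $P'$. \hfill $\Box$

\begin{Corollary}
Assume that $G$ has no elements of order $p$ and let $X$ be a finite
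dimensional $G$-CW-complex.

(i) If $X$ is non-empty and connected, the action is free and
$H_i(X,\F_p)\in{\tt Perm}(\F_pG)$ for all $i$, then
$\cd_{\F_p}G<\infty$.

(ii) If $\cd_{\F_p}G=\infty$ and $G$ acts freely on $X\setminus X^G$ and
trivially on $H_*(X,\F_p)$, then the inclusion $X^G\subseteq X$ induces
an isomorphism in mod $p$ homology.
\end{Corollary}

\noindent
{\em Proof.}
(i) We apply Proposition 4.1 to the cellular chain complex of $X$,
noting that $H_0(X,\F_p)=\F_p$.

(ii) Each module $N=H_i(X,X^G;\F_p)$ fits into an exact sequence
$0\rightarrow U\rightarrow N\rightarrow V\rightarrow 0$, where $G$ acts
trivially on $U$ and $V$. The relative cellular chain complex is a
bounded complex of free modules, so that $N\in\Fin$ by Proposition 4.1.
Then, $U[1]\simeq V$ in $\cS$ and (4) implies that $U,V\in\Fin$. Since
$\cd_{\F_p}G=\infty$, a module with trivial action and finite projective
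dimension is zero. Hence, $N=0$. \hfill $\Box$

\medskip

\noindent
Assertion (ii) may be compared with Smith theory, where the fixed set
of a $p$-group acting on a sphere can be a sphere of lower dimension.
The next result allows torsion in the group.

\begin{Corollary}
Under either of the following assumptions, the finite subgroups of $G$
have bounded order and $\underline{E}G$ has a finite dimensional model:

(i) $G$ acts freely on a non-empty finite dimensional CW-complex $X$,
whose reduced integral homology is annihilated by a positive integer.

(ii) For some $n\geq\cd_{\Q}G$, the functor $H^{n+1}(G,\_\!\_)$ on
$\Z G$-modules commutes with direct limits.
\end{Corollary}

\noindent
{\em Proof.}
In case (i), $\Z$ is isomorphic in $\cS(\Z G)$ to the cone of the
augmentation of the cellular chain complex of $X$. This cone is an
iterated extension of shifts of finitely many modules of finite
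exponent, so that its identity morphism has finite order. Hence,
$\hH^0(G,\Z)$ is torsion. In case (ii), we have
$H^{n+1}(G,M)\otimes\Q\simeq H^{n+1}(G,M\otimes\Q)=0$ for all $M$. In
both cases, Theorem B applies. \hfill $\Box$

\medskip

\noindent
{\sc II.\ Recurring syzygies.}
A non-projective permutation module over a finite group may well be
periodic. In the absence of $p$-torsion, even a much weaker form of
recurrence is excluded.

\begin{Proposition}
Assume that $G$ has no elements of order $p$ and let $U$ be a
permutation $\F_pG$-module. If some syzygy $\Omega^sU$ is a direct
summand of a direct sum of a projective module and copies of the
modules $\Omega^iU$, $0\leq i<s$, then $\pd_{\F_pG}U<\infty$.
\end{Proposition}

\noindent
{\em Proof.}
A direct sum of copies of $\Omega^iU$ is an $i$-th syzygy of a
permutation module $V_i$. Thus, $U[-s]$ is a retract in $\cS$ of
$\bigoplus_{i<s}V_i[-i]$. The components of the retraction lie in the
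groups $\hExt^{i-s}_{\F_pG}(V_i,U)$, which vanish by Theorem A. Hence,
$U$ vanishes in $\cS$. \hfill $\Box$

\medskip

\noindent
Mislin and Talelli \cite{MT} conjecture that $\cd_{\Z}G<\infty$ for any
torsion-free group $G$, such that the syzygies $(R_i)_i$ of some
projective resolution of $\Z$ satisfy $R_s\simeq R_{s+q}$ with $q>0$.
This is proved for $\overline{\mathfrak{F}}$-groups in
\cite[Corollary 4.3]{ET}. Proposition 4.4 shows that the hierarchy is
only needed over $\Q$.

\begin{Corollary}
Let $G$ be a torsion-free group with $R_s\simeq R_{s+q}$ as above. If
all acyclic complexes of projective $\Q G$-modules are contractible,
then $\cd_{\Z}G\leq s$.
\end{Corollary}

\noindent
{\em Proof.}
By splicing, $R_s$ is a cokernel of a periodic acyclic complex ${\bf P}$
of projective $\Z G$-modules. Our assumption implies that
$R_s\otimes\Q$ is $\Q G$-projective. For any prime $p$, Proposition 4.4
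shows that the periodic $\F_pG$-module $R_s/pR_s$ has finite projective
dimension; it is therefore projective. Since $R_s$ is $\Z$-free, the
functors $\mathrm{Tor}_i^{\Z G}(\_\!\_,R_s)$, $i>0$, vanish on
$\Q G$-modules and on $\F_pG$-modules, and hence on all $\Z$-torsion
modules. The kernel and the cokernel of $N\rightarrow N\otimes\Q$ are
torsion for any right module $N$, so that these functors vanish
identically. Thus, $R_s$ is flat and so are all cokernels of ${\bf P}$.
They are then projective, by \cite[Theorem 2.5]{BG}. \hfill $\Box$

\medskip

\noindent
{\bf Remark 4.6.}
By \cite[Corollary 2.7]{ET}, the rational assumption in Corollary 4.5
holds for all groups in the class $\overline{\mathfrak{F}}(\Q)$ defined
there. It could be omitted if the vector spaces in Corollary 2.4 were
known to vanish. Here is a case that our method leaves open. Let
$\Gamma$ be a group of finite cohomological dimension with a central
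subgroup $A\simeq\Q$. The quotient $G=\Gamma/A$ is torsion-free, and the
$A$-coinvariants of a projective resolution of $\Z$ of finite length
form a complex $P\in\Fin(\Z G)$, with $H_0(P)=\Z$, $H_1(P)=\Q$ and no
other homology. As $P\otimes\Q$ also belongs to $\Fin(\Z G)$, we have
$\Z\simeq\Q[2]\simeq\Q$ in $\cS(\Z G)$ and hence
$\hH^{-2}(G,\Z)\simeq\hH^0(G,\Z)$. We do not know whether this group is
always zero, i.e.\ whether $\cd_{\Z}G$ is always finite.
\addtocounter{Lemma}{1}

\begin{thebibliography}{99}

\bibitem{Be} A.\ Beligiannis, The homological theory of contravariantly
finite subcategories: Auslander--Buchweitz contexts, Gorenstein
categories and (co-)stabilization, Comm.\ Algebra {\bf 28} (2000),
4547--4596.

\bibitem{BC} D.J.\ Benson and J.F.\ Carlson, Products in negative
cohomology, J.\ Pure Appl.\ Algebra {\bf 82} (1992), 107--129.

\bibitem{BG} D.J.\ Benson and K.R.\ Goodearl, Periodic flat modules, and
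flat modules for finite groups, Pacific J.\ Math.\ {\bf 196} (2000),
45--67.

\bibitem{BM} M.\ Bestvina and G.\ Mess, The boundary of negatively
curved groups, J.\ Amer.\ Math.\ Soc.\ {\bf 4} (1991), 469--481.

\bibitem{BS} B.\ Bhatt and P.\ Scholze, Projectivity of the Witt vector
affine Grassmannian, Invent.\ Math.\ {\bf 209} (2017), 329--423.

\bibitem{Br} K.S.\ Brown, Cohomology of groups, Grad.\ Texts in Math.\
{\bf 87}, Springer, 1982.

\bibitem{Bu} R.-O.\ Buchweitz, Maximal Cohen--Macaulay modules and Tate
cohomology, Math.\ Surveys Monogr.\ {\bf 262}, Amer.\ Math.\ Soc., 2021.

\bibitem{D} A.\ Dold, Homology of symmetric products and other functors
of complexes, Ann.\ of Math.\ {\bf 68} (1958), 54--80.

\bibitem{El} J.\ Elliott, Binomial rings, integer-valued polynomials,
and $\lambda$-rings, J.\ Pure Appl.\ Algebra {\bf 207} (2006), 165--185.

\bibitem{ET} I.\ Emmanouil and O.\ Talelli, Complexes of modules over
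hierarchical groups, preprint (2026), arXiv:2609.36823.

\bibitem{F} F.T.\ Farrell, An extension of Tate cohomology to a class of
infinite groups, J.\ Pure Appl.\ Algebra {\bf 10} (1977), 153--161.

\bibitem{Go} F.\ Goichot, Homologie de Tate--Vogel \'equivariante, J.\
Pure Appl.\ Algebra {\bf 82} (1992), 39--64.

\bibitem{K} P.H.\ Kropholler, On groups of type $(\mathrm{FP})_{\infty}$,
J.\ Pure Appl.\ Algebra {\bf 90} (1993), 55--67.

\bibitem{KM} P.H.\ Kropholler and G.\ Mislin, Groups acting on finite
dimensional spaces with finite stabilizers, Comment.\ Math.\ Helv.\
{\bf 73} (1998), 122--136.

\bibitem{LN} I.J.\ Leary and B.E.A.\ Nucinkis, Bounding the orders of
finite subgroups, Publ.\ Mat.\ {\bf 45} (2001), 259--264.

\bibitem{L} W.\ L\"uck, The type of the classifying space for a family
of subgroups, J.\ Pure Appl.\ Algebra {\bf 149} (2000), 177--203.

\bibitem{M} G.\ Mislin, Tate cohomology for arbitrary groups via
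satellites, Topology Appl.\ {\bf 56} (1994), 293--300.

\bibitem{MT} G.\ Mislin and O.\ Talelli, On groups which act freely and
properly on finite dimensional homotopy spheres, in: Computational and
geometric aspects of modern algebra, London Math.\ Soc.\ Lecture Note
Ser.\ {\bf 275}, Cambridge Univ.\ Press, 2000, 208--228.

\bibitem{S} J.-P.\ Serre, Cohomologie des groupes discrets, in:
Prospects in mathematics, Ann.\ of Math.\ Stud.\ {\bf 70}, Princeton
Univ.\ Press, 1971, 77--169.

\bibitem{W} C.A.\ Weibel, An introduction to homological algebra,
Cambridge Stud.\ Adv.\ Math.\ {\bf 38}, Cambridge Univ.\ Press, 1994.

\end{thebibliography}

\end{document}
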